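\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\Fh}{\widehat F}
\newcommand{\mm}{\mathbf m}
\newcommand{\nn}{\mathbf n}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
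\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title{Ranks in families and the Albanese kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Beilinson--Bloch conjecture predicts that a zero-cycle over a number field is determined, up to torsion, by its degree and its Albanese class. We show that for Jacobians of modular curves of prime level, and more generally for semistable modular abelian varieties over $\Q$ without repeated factors, this follows from the minimalist conjecture on analytic ranks in families. There is no restriction on the dimension, on the Mordell--Weil rank, or on the fields of definition of the points in the cycle. Unconditionally, we attach to each class in the Albanese kernel of a simple factor a family of $L$-functions of sign $-1$, and prove that the class is torsion as soon as one of them has a simple central zero.
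\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $Z$ be a smooth projective geometrically connected variety over a field $K$. Its Albanese kernel is the group
\[
T(Z):=\Ker\big(\CH_0(Z)_{\deg 0}\to \Alb(Z)(K)\big).
\]
If $K=\C$ and $Z$ carries a nonzero holomorphic $2$-form, then $T(Z)$ is enormous \cite{Mu}. Over a number field the opposite is expected.

\begin{conjecture}[Beilinson \cite{Be}, Bloch \cite{Bl84}]\label{conj:BB}
If $K$ is a number field, then $T(Z)$ is torsion.
\end{conjecture}

The difficulty is to find a source of rational equivalences which is available over number fields but not over $\C$. Love \cite{Lo} and Gazaki--Love \cite{GL} obtain many relations on abelian surfaces from rational curves on Kummer surfaces, and Prasanna and Srinivas (in unpublished work described in \cite{Lo}) used Heegner points to treat the cycles supported on rational points of certain products of elliptic curves. These results concern special subgroups of $T(Z)$. The whole group involves closed points of every degree, with arbitrary residue fields.

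The conjecture has recently acquired a Diophantine application. Let $X/\Q$ be a curve and let $V$ be the rational Tate module of its Jacobian. In depth two, the Chabauty--Kim method requires a generalised height pairing attached to a quotient of $\wedge^2V$. Dogra \cite{Do} shows how to compute this pairing from principal divisors on curves in $X\times X$, by a search which terminates if $T(X\times X)$ is torsion. The part of $T(X\times X)$ corresponding to $\wedge^2V$ is, up to torsion, $T(\Sym^2X)$. In this paper we deduce Conjecture \ref{conj:BB} for such varieties, when $X$ is a modular curve of prime level, from a conjecture in arithmetic statistics.

\subsection{The minimalist conjecture}
For a newform $f$ of weight two on $\Gamma_0(N)$, let $E_f$ be its Hecke field and $A_f/\Q$ its abelian variety.

\begin{definition}
A \emph{twisting family} consists of a dense open subset $U\subset\PP^n_\Q$ and connected finite \'etale covers $Y'\to Y\to U$ such that
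\begin{enumerate}
\item $Y'\to Y$ has degree two and is not a constant field extension;
\item the representation $\rho$ of $\pi_1(U)$ induced from the quadratic character of $Y'\to Y$ is absolutely irreducible.
\end{enumerate}
The \emph{generic rank} $r(f)$ of $f$ in the family is the dimension over $E_f$ of the part of $A_f(\Q(Y'))\otimes\Q$ on which the involution of $Y'$ over $Y$ acts by $-1$.
\end{definition}

For $u\in U(\Q)$ we obtain an Artin representation $\rho_u$. Suppose that $Y_u$ is the spectrum of a totally real field $F$, and let $\chi$ be the character of $Y'_u\to Y_u$. Then $L(f\otimes\rho_u,s)$ is the $L$-function of the twist by $\chi$ of the base change of $f$ to $F$, which exists by a theorem of Dieulefait \cite[Theorem 1.2]{Di}. The minimalist philosophy says that its order of vanishing is almost always as small as the generic rank and the sign permit.

\begin{conjecture}\label{conj:min}
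Suppose that $f$ does not have complex multiplication. In any twisting family, the set of $u\in U(\Q)$ such that $Y_u$ is the spectrum of a totally real field and
\[
\ord_{s=1}L(f\otimes\rho_u,s)\geq r(f)+2
\]
has density zero.
\end{conjecture}

For the family of all quadratic twists this is the density form of Goldfeld's conjecture \cite{Go}. In general it is the analytic form, for these families, of Silverman's density conjecture \cite{Si} and of the predictions of Katz and Sarnak \cite{KS}; see \cite{BMSW} for a discussion. For quadratic twists of elliptic curves the analogue for Selmer ranks is a theorem of Smith \cite{Sm}. For the families used below, the conjecture is open.

\subsection{Statement of results}
\begin{theorem}\label{thm:main}
Let $J/\Q$ be isogenous to a product of pairwise non-isogenous abelian varieties $A_f$, where the $f$ have squarefree level. If Conjecture \ref{conj:min} holds for these $f$, then $T(J)$ is torsion. That is,
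\[
\CH_0(J)\otimes\Q\simeq \Q\oplus \big(J(\Q)\otimes\Q\big).
\]
\end{theorem}

\begin{corollary}\label{cor:curves}
Assume Conjecture \ref{conj:min}. Then Conjecture \ref{conj:BB} holds over $\Q$ for
\begin{enumerate}
\item $J_0(p)$ and $\Sym^nX_0(p)$, for every prime $p$ and every $n$;
\item $X_0(M)\times X_0(N)$, for all coprime squarefree $M$ and $N$.
\end{enumerate}
The same is true for the quotients of these curves defined over $\Q$.
\end{corollary}

In particular, if $X$ is $X_0(p)$ or $X_0^+(p)$ and $D_1,D_2$ are divisors of degree zero on $X$, then Conjecture \ref{conj:min} implies that the search of \cite{Do} terminates on the cycle $D_1\boxtimes D_2+D_2\boxtimes D_1$.

We stress that Theorem \ref{thm:main} is conditional: we do not prove Conjecture \ref{conj:BB} outright for any new variety. However, very little of Conjecture \ref{conj:min} is used, as the following unconditional statement shows.

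\begin{theorem}\label{thm:criterion}
Let $f$ have squarefree level, and let $z\in T(A_f)$. There is a twisting family with $r(f)=1$, and a set $\Omega\subset U(\Q)$ of positive density, such that
\begin{enumerate}
\item $L(f\otimes\rho_u,s)$ is entire and has sign $-1$ for every $u\in\Omega$;
\item if $L'(f\otimes\rho_u,1)\neq0$ for a single $u\in\Omega$, then $z$ is torsion.
\end{enumerate}
\end{theorem}

Thus one counterexample to Conjecture \ref{conj:BB} for $A_f$ would produce a family of generic rank one in which a positive proportion of the members have analytic rank at least three.

\subsection{Heegner points}
The proof has two steps. In section \ref{sec:move} we show that any class in $T(J)$ can be written in terms of the square, for the Pontryagin product, of a single point $x$ on a quadratic twist of $J$ over a totally real field. The field, the twist and the point move in a family parametrised by a projective space, and $x$ accounts for the whole of the generic rank. Passing to a twist makes the rank of $J(\Q)$ irrelevant. If a member of the family has analytic rank one, then the theorems of Gross--Zagier and Kolyvagin, in the form given in \cite{YZZ13} and \cite{Ne}, force $x$ to be a multiple of a Heegner point. This is the step which has no analogue over $\C$.

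In section \ref{sec:heegner} we show that the square of a Heegner point vanishes. Products of Heegner points occur as Fourier coefficients of Kudla's generating series \cite{Ku} on the square of a Shimura curve. We prove that the relevant component of this series is a Hilbert--Siegel cusp form, and then that no such cusp form exists. Modularity rests on the work of W. Zhang \cite{Zh} and Yuan--Zhang--Zhang \cite{YZZ09}, together with an automatic convergence statement. Such statements were proved over $\Q$ by Bruinier and Westerholt-Raum \cite{BR}, and in the unitary case by Raum \cite{Raum}. We include a proof of the case we need, following the strategy of Pollack \cite{Po24,Po26}, which combines reduction theory with a quantitative Sturm bound. The use of Hecke invariance to show that a cycle vanishes, as in Lemma \ref{lem:FJ}, is in the spirit of Qiu and Zhang \cite{QZ}.

\subsection{Conventions}
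Points of $\PP^n(\Q)$ are ordered by height. We use that thin sets have density zero, and that finitely many nonempty open local conditions cut out a set containing one of positive density \cite{Se}. Motives are covariant Chow motives, and $\LL$ is the Lefschetz motive. For a number field $F$ we write $\A$ for its ad\`eles, $\Fh$ for its finite ad\`eles, $\Oh\subset\Fh$ for the integral ones, and $|\cdot|_f$ for the norm on $\Fh^\times$. For a symmetric matrix $T$ we put $T[a]={}^taTa$, and $T\succ0$ means totally positive definite. The twist of an abelian variety $A$ by a quadratic character $\chi$ is written $A^\chi$, and is identified with $A$ over $\Qbar$.

\section{Moving zero-cycles}\label{sec:move}
Chow groups with rational coefficients are invariant under isogeny. We may therefore assume that $J=\prod_{f\in\mathcal F}A_f$, with pairwise non-isogenous factors.

\subsection{The Pontryagin ring}
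Let $R=\CH_0(J_{\Qbar})\otimes\Q$, with the product $[x][y]=[x+y]$. It contains $\CH_0(J)\otimes\Q$. The ideal of cycles of degree zero is nilpotent \cite{Bl76}, so
\[
\ell(x):=\log[x]=\sum_{k\geq1}\frac{(-1)^{k-1}}{k}([x]-[0])^k
\]
is a finite sum of bounded length, and $\ell:J(\Qbar)\to R$ is a homomorphism. Our aim in this section is the following.

\begin{proposition}\label{prop:move}
Let $z\in T(J)$ and let $S$ be a finite set of primes. There are a twisting family with $r(f)=1$ for all $f\in\mathcal F$, an odd integer $d\geq3$, an integer $M\geq1$ and a set $\Omega\subset U(\Q)$ of positive density, such that the following hold for each $u\in\Omega$.
\begin{enumerate}
\item $Y_u=\Spec F$ with $F$ totally real of degree $d$, and $\rho_u$ is absolutely irreducible.
\item $F\otimes\Q_p\simeq\Q_p(\sqrt p)\times\Q_p^{d-2}$ for $p\in S$, and the character $\chi$ of $Y'_u\to Y_u$ is trivial at all places above $S\cup\{\infty\}$.
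\item There are points $x\in J^\chi(F)$ and $x'\in J(F)$ such that
\[
Mz=\sum_{\sigma:F\to\Qbar}\sigma\big(\ell(x)^2[x']\big)\qquad\text{in }R.
\]
\end{enumerate}
\end{proposition}

Note that $\ell(x)^2$ is unchanged when $x$ is replaced by $-x$, so the sum makes sense.

Fix an elliptic curve $E/\Q$ with a rational point $t$ of order two. Put $\widetilde Z=J\times J\times E$ and
\[
\iota(x,x',e)=(-x,x',e+t).
\]
The involution $\iota$ has no fixed points. Let $q:\widetilde Z\to Z$ be the quotient, and $o=q(0)\in Z(\Q)$. The function $(x,x',e)\mapsto\ell(x)^2[x']$ is a fixed $\Q$-linear combination of the functions $[kx+x']$, so it respects rational equivalence. It is also invariant under $\iota$. Composing it with $\frac12q^*$ gives a homomorphism
\[
\kappa:\CH_0(Z_{\Qbar})\otimes\Q\to R,\qquad \kappa\big(q(x,x',e)\big)=\ell(x)^2[x'],
\]
with $\kappa(o)=0$.

\begin{lemma}\label{lem:kappa}
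A positive multiple of $z$ is of the form $\kappa(\zeta)$, where $\zeta$ is a zero-cycle of degree zero on $Z$, defined over $\Q$.
\end{lemma}
\begin{proof}
Write $z=\sum n_i[x_i]$ over $\Qbar$, the sum being Galois stable. Since $\sum n_i=0$ and $\sum n_ix_i=0$, we have
\[
z=\sum_i n_i\exp\ell(x_i)=\sum_{s\geq2}\frac{z_s}{s!},\qquad z_s:=\sum_in_i\ell(x_i)^s.
\]
For $k\in\Z$, the cycle $\sum n_i\,q(x_i,kx_i,0)$ is defined over $\Q$ and has degree zero. Its image under $\kappa$ is $\sum_{s\geq2}k^{s-2}z_s/(s-2)!$. Each $z_s$ is a $\Q$-linear combination of these images.
\end{proof}

\subsection{A curve through the cycle}
\begin{lemma}\label{lem:curve}
There is a smooth curve $C\subset Z$ over $\Q$, containing $o$ and the support of $\zeta$, such that $\widetilde C=q^{-1}(C)$ is geometrically connected and the map
\begin{equation}\label{eqn:hom}
\Hom_\Q(\widetilde Z,J)\otimes\Q\to\Hom_\Q(\Jac\widetilde C,J)\otimes\Q
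\end{equation}
is an isomorphism.
\end{lemma}
\begin{proof}
Let $P$ be the linear system of divisors in a sufficiently ample class which pass through the given points. By Bertini's theorem, a dense open subset $\mathcal P$ of $P^{\dim Z-1}$ parametrises smooth complete intersection curves. Their preimages in $\widetilde Z$ are complete intersections of ample divisors. Hence they are geometrically connected and generate $\widetilde Z$, so that \eqref{eqn:hom} is injective. They all pass through $0$.

Let $\widetilde{\mathcal C}\to\mathcal P$ be the family of these preimages. Over the complement of finitely many points, the fibres of $\widetilde{\mathcal C}\to\widetilde Z$ are open subsets of products of projective spaces. So every rational map $\widetilde{\mathcal C}\dashrightarrow J$ factors through $\widetilde Z$, and is a homomorphism up to translation. This proves the analogue of \eqref{eqn:hom} for the generic fibre, over $\Q(\mathcal P)$.

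By Hilbert's irreducibility theorem for $l$-adic Lie extensions \cite[\S10.6]{Se}, there is a point of $\mathcal P(\Q)$ at which $\mathrm{Gal}(\Qbar/\Q)$ has the same image as $\pi_1(\mathcal P)$ on the $l$-adic Tate module of $\Jac(\widetilde{\mathcal C})\times J$. By Faltings' theorem on homomorphisms over finitely generated fields \cite{Fa}, the group of homomorphisms to $J$ has the same rank at this point as at the generic point. (This specialisation argument is that of \cite{No}.)
\end{proof}

Let $g\geq1$ be the genus of $C$. For $v\in S\cup\{\infty\}$, call an effective divisor $D$ of degree $d$ on $C_{\Q_v}$ \emph{good} if $\widetilde C\to C$ has a section over $D$ and
\[
\mathcal O_D\simeq\R^d\quad(v=\infty),\qquad \mathcal O_D\simeq\Q_p(\sqrt p)\times\Q_p^{d-2}\quad(v=p).
\]
This is an open condition on $D$. At the real place, the next lemma is close to a theorem of Scheiderer \cite{Sc}.

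\begin{lemma}\label{lem:local}
There are an odd integer $d\geq2g+1$ and an integer $k\geq1$ such that, for every $v\in S\cup\{\infty\}$, the linear system $|k\zeta+d\,o|$ contains a good divisor over $\Q_v$.
\end{lemma}
\begin{proof}
Let $C_v\subset C(\Q_v)$ be the image of $\widetilde C(\Q_v)$, an open neighbourhood of $o$. Let $G_v$ be the compact group $\Jac(C)(\Q_v)$, and consider
\[
s_n:C_v^n\to G_v,\qquad (P_i)\mapsto\sum(P_i-o).
\]
Let $\Sigma_{n,v}$ be the image of the set of tuples with distinct entries. We claim that $\Sigma_{n,v}$ is a neighbourhood of $0$ for all large $n$.

Since $C_v$ is infinite, $s_g$ is a local isomorphism at some tuple. Its image then contains a neighbourhood of the value $a$ at that tuple. By compactness, $-ja$ lies in this neighbourhood for some $j\geq1$. Take $j$ copies of the tuple, one tuple with value $-ja$, and any number of copies of $o$. For all large $n$ this gives a point of $s_n^{-1}(0)$ at which $s_n$ is a submersion. Near that point the fibre is a manifold of dimension $n-g$. The general member of $|n\,o|$ is reduced, so the tuples in the fibre with a repeated entry lie in an algebraic set of smaller dimension. The claim follows.

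Choose $d$ large and odd, so that $\Sigma_{d,\infty}$ and all the $\Sigma_{d-2,p}$ are neighbourhoods of $0$. For $p\in S$, choose a point of $\widetilde C(\Q_p(\sqrt p))$ close to $0$ whose image in $C$ is not $\Q_p$-rational. It defines a divisor $D_p$ of degree two with $2o-D_p$ in the interior of $\Sigma_{d-2,p}$. Hence, for each $v$, the classes $D-d\,o$ with $D$ good form a neighbourhood of $0$ in $G_v$. As $\prod_vG_v$ is compact, some positive multiple of $\zeta$ lies in all these neighbourhoods.
\end{proof}

\subsection{The family}
\begin{proof}[Proof of Proposition \ref{prop:move}]
Let $U\subset|k\zeta+d\,o|\simeq\PP^{d-g}_\Q$ be the locus of reduced divisors, let $Y\subset C\times U$ be the universal divisor, and let $Y'=Y\times_C\widetilde C$. The linear system is very ample. So $Y$ is a dense open subset of a projective bundle over $C$, and the complement of the diagonal in $Y\times_UY$ is a dense open subset of a projective bundle over the complement of the diagonal in $C\times C$. In particular $Y'$ is geometrically connected.

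Let $\mathcal L$ be the rank one local system on $C$ defined by $\widetilde C$. The geometric endomorphisms of $\rho$ are the sections of $\mathcal L\boxtimes\mathcal L$ over $(Y\times_UY)_{\Qbar}$. This local system is nontrivial on $(C\times C)_{\Qbar}$, so only the diagonal contributes. Hence $\rho$ is absolutely irreducible, and we have a twisting family.

We have $A_f(\Q(Y'))=A_f(\Q(\widetilde C))$, and the involution acts trivially on constant maps. By Lemma \ref{lem:curve}, after tensoring with $\Q$ the $(-1)$-eigenspace is that of $\iota$ on $\Hom_\Q(\widetilde Z,A_f)$. This is $\Hom_\Q(J,A_f)\otimes\Q=E_f$, so $r(f)=1$.

By Lemma \ref{lem:local} and Hilbert's irreducibility theorem, there is a set $\Omega$ of positive density consisting of points $u$ for which $Y_u$ is good at every $v\in S\cup\{\infty\}$, $Y'_u$ is connected, and $\rho_u$ has the same image as $\rho$. This gives (1) and (2). Let $(x,x',e)\in\widetilde C(\Qbar)$ lie above the tautological $F$-point of $Y_u$. Then $\mathrm{Gal}(\Qbar/F)$ acts on it through $\chi$ and $\iota$, so $x\in J^\chi(F)$ and $x'\in J(F)$. Finally $Y_u$ is rationally equivalent to $k\zeta+d\,o$ on $Z$. Thus $k\kappa(\zeta)=\kappa(Y_u)$, which gives (3).
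\end{proof}

\section{Products of Heegner points}\label{sec:heegner}
In this section $F\subset\R$ is a totally real field of odd degree $d\geq3$. Let $B$ be the quaternion algebra over $F$ which is ramified exactly at the other $d-1$ real places. Let $X$ be the tower of projective Shimura curves over $F$ attached to $B^\times/F^\times$. Its complex points are written $[z,b]$, with $z\in\mathcal H^\pm=\C-\R$ and $b\in\widehat B^\times/\Fh^\times$. Complex conjugation sends $[z,b]$ to $[\bar z,b]$ \cite{MS}.

Let $A/F$ be a product of pairwise non-isogenous simple quotients of the Jacobians of these curves. Following \cite[\S3.2]{YZZ13}, let $\Pi_A$ be the space of morphisms $X\to A$, tensored with $\Q$, which send the Hodge class to zero. The algebra $\End(A)\otimes\Q$ is a product of totally real fields. If $e_i$ are the primitive idempotents of $\End(A)\otimes\C$, then the $\widehat B^\times$-modules $e_i(\Pi_A\otimes\C)$ are the finite parts of pairwise non-isomorphic cuspidal representations $\pi_i$ of $\PGL_2(\A)$. We use the same letter for $\pi_i$ and its finite part.

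Let $K\subset B$ be a CM extension of $F$, with fixed points $z_K,\bar z_K\in\mathcal H^\pm$. Give $[K]=K^\times\backslash\widehat K^\times/\Fh^\times$ total volume one. The Heegner point attached to $\phi\in\Pi_A$ is
\[
P_K(\phi)=\int_{[K]}\phi([z_K,t])\,dt\in A(K)\otimes\Q.
\]
The integral is a finite average. We extend $\ell$ linearly to a map from $A(\C)\otimes\C$ to $\CH_0(A_\C)\otimes\C$. The latter contains $\CH_0(A_{\Qbar})\otimes\Q$.

\begin{proposition}\label{prop:heegner}
If $x\in A(F)\otimes\Q$ is of the form $P_K(\phi)$, then $\ell(x)^2=0$.
\end{proposition}

Writing $x=\sum e_ix$, we must show that $\ell(e_ix)\ell(e_jx)=0$ for all $i,j$. The case $i=j$ is geometric.

\begin{lemma}\label{lem:diag}
$\ell(e_ix)^2=0$ for every $x\in A(\C)\otimes\C$.
\end{lemma}
\begin{proof}
We use motives with complex coefficients. By \cite{DM,Kun}, $h(A)=\bigoplus_s\Sym^sh_1(A)$ compatibly with the Pontryagin product, $\ell(x)$ lies in $\CH_0(h_1(A))$, and a polarisation gives $h_1(A)\simeq h_1(A)^\vee\otimes\LL$. The Rosati involution fixes $e_i$, so the summand $M_i=e_ih_1(A)$ is self-dual in the same sense. Its cohomology is two-dimensional and of odd degree. The duality exhibits $\LL$ as a direct summand of $\Sym^2M_i$, whose cohomology is one-dimensional. The complement is finite-dimensional in the sense of Kimura and has no cohomology, so it is zero \cite{Ki}. Thus $\ell(e_ix)^2\in\CH_0(\LL)=0$.
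\end{proof}

\subsection{The generating series}
Fix $i\neq j$, vectors $\phi\in\pi_i$ and $\phi'\in\pi_j$, and a linear form $\vartheta$ on $\CH_0(A_\C)\otimes\C$. Put
\[
\Phi(y_1,y_2)=\vartheta\big(\ell(\phi(y_1))\,\ell(\phi'(y_2))\big),\qquad y_1,y_2\in X(\C).
\]
This is a linear combination of functions $\vartheta([\phi_1(y_1)+\phi_2(y_2)])$, with $\phi_1,\phi_2$ morphisms. So it respects rational equivalence at any sufficiently deep finite level.

Let $V$ be the quadratic space $B$ with its reduced norm $Q$. The group $H=\SO(V)$ consists of the pairs $(b_1,b_2)$ of equal norm, modulo scalars, acting by $v\mapsto b_1vb_2^{-1}$. For $z=(z_1,z_2)\in(\mathcal H^\pm)^2$ and $h=(b_1,b_2)\in H(\Fh)$, write $\Phi(z,h)$ for $\Phi([z_1,b_1],[z_2,b_2])$. If $Q(v)\succ0$, let $\mathcal D_v=\{(vz,z):z\in\mathcal H^\pm\}$. If $\mathbf v=(v_1,v_2)\in V^2$ has Gram matrix $T\succ0$ (normalised so that $T_{kk}=Q(v_k)$), then $\mathcal D_{\mathbf v}=\mathcal D_{v_1}\cap\mathcal D_{v_2}$ consists of two points. For a Schwartz function $\varphi\in\mathcal S(\widehat V^2)$ put
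\begin{equation}\label{eqn:cT}
c_T(\varphi)=\sum_{z\in\mathcal D_{\mathbf v}}\int_{H_{\mathbf v}(F)\backslash H(\Fh)}\varphi(h^{-1}\mathbf v)\,\Phi(z,h)\,dh,
\end{equation}
where $H_{\mathbf v}$ is the stabiliser. By Witt's theorem this depends only on $T$. Up to a constant, it is the value of $\Phi$ on Kudla's weighted zero-cycle $Z(T,\varphi)$. For all other $T\in\Sym_2(F)$ put $c_T=0$.

Let $\psi$ be the standard character of $\A/F$. Let $\mm(a)$ and $\nn(b)$, for $a\in\GL_2$ and $b\in\Sym_2$, be the usual elements of the Siegel parabolic of $\Sp_4$. The Weil representation $\omega$ satisfies
\[
\omega(\mm(a))\varphi(\mathbf v)=|\det a|^2\varphi(\mathbf va),\qquad \omega(\nn(b))\varphi(\mathbf v)=\psi(\tr Q(\mathbf v)b)\varphi(\mathbf v).
\]
For $g=(g_f,g_\infty)\in\Sp_4(\A)$ define
\[
W_T(g,\varphi)=c_T(\omega(g_f)\varphi)\prod_{v|\infty}j(g_v,i)^{-2}e^{2\pi i\tr(T_v\,g_v(i))},
\]
where $j$ is the scalar automorphy factor. The factor at $v$ is the value, at a pair with Gram matrix $T_v$, of the translate by $g_v$ of the Gaussian in the Weil representation of a \emph{positive definite} quaternary space. We have
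\begin{equation}\label{eqn:sym}
W_T(\nn(b)g)=\psi(\tr Tb)W_T(g),\qquad W_T(\mm(\gamma)g)=W_{T[\gamma]}(g)
\end{equation}
for $b\in\Sym_2(\A)$ and $\gamma\in\GL_2(F)$. Embed $\SL_2$ in $\Sp_4$ using the first variable.

\begin{lemma}\label{lem:FJ}
For each $m\succ0$, the series
\[
J_m(g,\varphi)=\sum_{T_{22}=m}W_T(g,\varphi)
\]
converges absolutely and locally uniformly, and is left invariant under $\SL_2(F)$.
\end{lemma}
\begin{proof}
This is the argument of \cite{Zh,YZZ09}. Choose $v_2\in V$ with $Q(v_2)=m$, and let $V'=v_2^\perp$ and $H'=\SO(V')$. For $h\in H(\Fh)$, the map $(z,h')\mapsto(z,h'h)$ on $\mathcal D_{v_2}\times H'(\Fh)$ identifies the Shimura curve of $V'$ with a Hecke translate of the diagonal of $X\times X$. Restricting $\Phi$ to it gives a linear form $\Phi_h$ on its Picard group.

We first observe that $\Phi_h$ kills the Hodge class. Indeed, evaluation of $\Phi$ on the Hodge class of the diagonal, divided by its degree, is independent of the level. As a function of $(\phi,\phi')$ it is a $\widehat B^\times$-invariant bilinear form on $\pi_i\times\pi_j$. It vanishes because $\pi_i^\vee\simeq\pi_i\not\simeq\pi_j$. Replacing $\phi$ and $\phi'$ by translates gives the claim for every $h$.

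By \cite[Theorem 1.3]{YZZ09}, the generating series of special divisors on this curve, whose constant term is a multiple of the Hodge class, converges absolutely to an automorphic form of weight $3/2$ with values in the Picard group. Applying $\Phi_h$ gives a form with no constant term. Its coefficient at $\nu=Q(v')\succ0$, for $v'\in V'$ and $\varphi'\in\mathcal S(\widehat V')$, is a fixed multiple of
\[
\sum_{z\in\mathcal D_{v'}\cap\mathcal D_{v_2}}\int_{H'_{v'}(F)\backslash H'(\Fh)}\varphi'(h'^{-1}v')\,\Phi(z,h'h)\,dh'.
\]

Now write $v_1=v'+\lambda v_2$ with $v'\in V'$ and $\lambda\in F$, and integrate in \eqref{eqn:cT} first over $H'(\Fh)$. The remaining integral, over $h\in H'(\Fh)\backslash H(\Fh)$, is a finite sum. The action of $\SL_2(\A)$ on the first variable is the tensor product of the Weil representations of $V'$ and $Fv_2$. At infinity, we may take $g_\infty$ in the Klingen parabolic, and then the translated Gaussian is the product of a translated Gaussian in $v'$ and a Schwartz function of $\lambda$. It follows that, as a function of $s\in\SL_2(\A)$, $J_m(sg,\varphi)$ is a finite sum of products of the above forms of weight $3/2$ with theta series of $Fv_2$. Each product is $\SL_2(F)$-invariant.
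\end{proof}

\subsection{Convergence}
Nothing is known a priori about the size of $\Phi$, since $\vartheta$ is arbitrary. The following bound comes from the symmetries alone.

\begin{lemma}\label{lem:conv}
The series $\Theta(g,\varphi)=\sum_TW_T(g,\varphi)$ converges absolutely to a holomorphic cusp form of parallel weight two on $\Sp_4(\A)$.
\end{lemma}
\begin{proof}
Let $\mathcal W\subset\mathcal S(\widehat V^2)$ be a finite-dimensional $\Sp_4(\Oh)$-stable subspace containing $\varphi$, with an invariant inner product. We regard $W_T$ and $J_m$ as functions with values in $\mathcal W^*$. Their norms are right invariant under the standard maximal compact subgroup. Unless stated otherwise, constants depend only on $F$ and $\mathcal W$.

\smallskip
\emph{Step 1: the quantity to be bounded.} For $T\succ0$ and $a\in\GL_2(\A)$ we can write
\begin{equation}\label{eqn:b}
\|W_T(\mm(a))\|=b(T,a_f)\prod_{v|\infty}\det(T[a_v])\,e^{-2\pi\tr T[a_v]}.
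\end{equation}
By \eqref{eqn:sym}, $b(T,a_f)$ depends only on the isometry class of the lattice $\Lambda=F^2\cap a_f\Oh^2$ with the quadratic form $T$, and we denote it by $b(\Lambda)$. An open subgroup of $\nn(\Sym_2(\Fh))$ acts trivially on $\mathcal W$. So there is an integer $N$ such that $b(\Lambda)=0$ unless $T[a_f]$ has entries in $N^{-1}\Oh$. Put $\Delta(\Lambda)=|\det T[a_f]|_f^{-1}$ and
\[
\mathcal B(t)=\sup\{b(\Lambda):\Delta(\Lambda)\leq t\}.
\]
This is finite, as there are finitely many classes of totally definite integral lattices of bounded discriminant. We will show that, when $\Delta=\Delta(\Lambda)$ is sufficiently large,
\begin{equation}\label{eqn:rec}
b(\Lambda)\leq\Delta\cdot\mathcal B(\Delta^{2/3}).
\end{equation}

Fix $\Lambda$ with $b(\Lambda)\neq0$. By Minkowski's theorem applied to the trace form, $\Lambda$ contains a nonzero vector $e$ with $N_{F/\Q}(T[e])\ll\Delta^{1/2}$. Take $e$ as second basis vector, and take the first basis vector orthogonal to it. Then $\Lambda$ is represented by a pair $(T_{\nu_0},a(\alpha_0,y_0))$, where
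\[
T_\nu=\begin{pmatrix}\nu&0\\0&m\end{pmatrix},\qquad a(\alpha,y)=\begin{pmatrix}\alpha&0\\\beta y&\beta\end{pmatrix},\qquad \mu:=|m\beta^2|_f^{-1}\ll\Delta^{1/2}.
\]
Integrality gives $\mu\gg1$. We keep $m$ and $\beta$ fixed, and complete $\beta$ to an id\`ele by requiring $m\beta_v^2=1$ for $v|\infty$. For $\nu\succ0$ and $\alpha_f\in\Fh^\times$ put
\[
\delta=|\nu\alpha_f^2|_f^{-1},\qquad I(\nu,\alpha_f)=\delta^{1/4}\Big(\sum_{y\in\Fh/\Oh}b\big(T_\nu,a(\alpha_f,y)\big)^2\Big)^{1/2}.
\]
All lattices in this sum have discriminant $\delta\mu$. The entries of $T_\nu[a(\alpha,y)]$ are $\nu\alpha^2+m\beta^2y^2$, $m\beta^2y$ and $m\beta^2$. Hence only $O(\mu)$ classes $y$ can contribute. Moreover, for given $\alpha_f$, the $\nu$ with $I(\nu,\alpha_f)\neq0$ lie in $O(\mu)$ cosets of the lattice $F\cap\alpha_f^{-2}N^{-1}\Oh$.

\smallskip
\emph{Step 2: an invariant function on $\SL_2$.} Let $\mathcal N$ be the Heisenberg group generated by the elements $u(\lambda)=\mm\left(\begin{smallmatrix}1&0\\\lambda&1\end{smallmatrix}\right)$ and the $\nn(b)$ with $b_{11}=0$. It is normalised by $\SL_2$, and $J_m$ is left invariant under $\mathcal N(F)$ by \eqref{eqn:sym}. For $s\in\SL_2(\A)$ put
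\[
\Psi(s)^2=|\beta|^{-1}\int_{\mathcal N(F)\backslash\mathcal N(\A)}\big\|J_m\big(u\,s\,\mm(\diag(1,\beta))\big)\big\|^2du.
\]
By Lemma \ref{lem:FJ}, $\Psi$ is continuous and left $\SL_2(F)$-invariant. It is also right invariant under the maximal compact subgroup of $\SL_2(\A)$.

We have $J_m(g)=\sum_{\lambda\in F}\sum_\nu W_{T_\nu}(u(\lambda)g)$. Under the off-diagonal elements $\nn(b)$, the terms with different $\lambda$ transform by different characters. We apply Parseval's formula, unfold the sum over $\lambda$ to an integral over $\A$, and substitute $\lambda\alpha=\beta y$. For $s=\left(\begin{smallmatrix}1&\xi\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}\alpha&0\\0&\alpha^{-1}\end{smallmatrix}\right)$ this gives
\[
\Psi(s)=\Big\|\sum_\nu\psi(\nu\xi)\,w_\nu(\alpha)\Big\|,
\]
where $w_\nu(\alpha)\in L^2(\A,\mathcal W^*)$ is the function $y\mapsto|\alpha|^{-1/2}W_{T_\nu}(\mm(a(\alpha,y)))$. By \eqref{eqn:b} and the product formula $|\alpha|^2=\delta^{-1}\prod_{v|\infty}\nu\alpha_v^2$, we have
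\begin{equation}\label{eqn:w}
\|w_\nu(\alpha)\|=c\,I(\nu,\alpha_f)\prod_{v|\infty}(\nu\alpha_v^2)^{3/4}e^{-2\pi\nu\alpha_v^2},
\end{equation}
with $c>0$ depending only on $F$.

Let $\mathcal M=\sup\Psi$. By reduction theory for $\SL_2$, it suffices to take the supremum over those $s$ for which $\alpha_f$ lies in a fixed finite set and all $\alpha_v\geq c_0$, for a fixed $c_0>0$. We check that $\mathcal M$ is finite. When all $\alpha_v=c_0/2$, the Fourier coefficients $w_\nu(\alpha)$ are bounded independently of $\nu$. By \eqref{eqn:w} they are then $O(e^{-\pi c_0^2\Tr\nu})$ throughout the region $\alpha_v\geq c_0$, with a constant depending on $J_m$ and $\beta$. This is summable.

Fourier inversion now gives $\|w_\nu(\alpha)\|\leq\mathcal M$ for all $\nu$ and $\alpha$. Taking $\nu\alpha_v^2=1$ in \eqref{eqn:w}, we obtain
\begin{equation}\label{eqn:hecke}
I(\nu,\alpha_f)\ll\mathcal M\qquad\text{for all }\nu\text{ and }\alpha_f.
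\end{equation}

\smallskip
\emph{Step 3: the recursion.} On the region above, \eqref{eqn:w} gives
\[
\Psi(s)\ll\sum_{\nu\succ0}I(\nu,\alpha_f)\,e^{-\pi c_0^2\Tr\nu}.
\]
Each of the $O(\mu)$ relevant cosets contains $O((1+L)^d)$ totally positive elements of trace at most $L$. By \eqref{eqn:hecke}, the terms with $\Tr\nu>L$ therefore contribute $O(\mathcal M\mu e^{-c_0^2L})$. This is at most $\mathcal M/2$ when $L$ is a sufficiently large constant multiple of $\log\Delta$.

For the remaining terms $\delta\ll L^d$, so $\delta\mu\leq\Delta^{2/3}$ once $\Delta$ is large. Thus $I(\nu,\alpha_f)\ll L^{d/4}\mu^{1/2}\mathcal B(\Delta^{2/3})$ for these terms, and
\[
\mathcal M\ll L^{d/4}\mu^{3/2}\,\mathcal B(\Delta^{2/3})\ll L^{d/4}\Delta^{3/4}\,\mathcal B(\Delta^{2/3}).
\]
For $(\nu_0,\alpha_0)$ we have $\delta=\Delta/\mu\geq1$. So $b(\Lambda)\leq I(\nu_0,\alpha_0)\ll\mathcal M$, and \eqref{eqn:rec} follows.

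By induction, \eqref{eqn:rec} implies that $\mathcal B(t)/t^3$ is bounded for $t\geq1$. Hence $\Theta$ converges absolutely and locally uniformly. It is invariant under the $F$-points of the Siegel parabolic by \eqref{eqn:sym}, and under $\SL_2(F)$ by Lemma \ref{lem:FJ}. These generate $\Sp_4(F)$. For every $g_f$, it corresponds to a holomorphic function of weight two whose Fourier expansion involves only $T\succ0$. So it is a cusp form.
\end{proof}

\subsection{Vanishing}
\begin{lemma}\label{lem:vanish}
$\Theta(g,\varphi)=0$ for all $g$ and $\varphi$.
\end{lemma}
\begin{proof}
Suppose not. The map $\varphi\mapsto\Theta(\cdot,\varphi)$ is $\Sp_4(\Fh)$-equivariant, and has nonzero projection to some irreducible cuspidal representation $\Pi$. At a finite place $v$, $\Pi_v$ is then a quotient of the Weil representation of the split space $V_v$. At a real place, $\Pi_v$ is the irreducible lowest weight module of scalar weight two. This is the module generated by the Gaussian in the Weil representation of the positive definite quaternary space.

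The expression \eqref{eqn:cT} is invariant under the simultaneous action of $H(\Fh)$ on $\varphi$ and on $\phi\otimes\phi'$. At almost all places, $\phi\otimes\phi'$ is a spherical eigenvector for $H$, whose Satake parameter in $\SO_4(\C)$ is the tensor product of those of $\pi_i$ and $\pi_j$. The unramified theta correspondence is given by the inclusion $\SO_4(\C)\subset\SO_5(\C)$ \cite{Ral}. So the partial standard $L$-function of $\Pi$, away from a large finite set of places $\Sigma$, is
\[
L^\Sigma(s,\Pi)=\zeta_F^\Sigma(s)\,L^\Sigma(s,\pi_i\times\pi_j).
\]
The second factor does not vanish at $s=1$ \cite{Sh}, so $L^\Sigma(s,\Pi)$ has a pole there.

By a theorem of Kudla, Rallis and Soudry (\cite{KRS}, \cite[\S7.2]{KR}), a cuspidal representation of $\Sp_4$ over a totally real field with such a pole has a nonzero global theta lift to some quaternary quadratic space $V''$ over $F$ of trivial discriminant. After changing the sign of the form if necessary, each $\Pi_v$ is a quotient of the Weil representation of $V''_v$. The space $V''$ is similar to the norm form of a quaternion algebra $B''$ over $F$.

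An irreducible representation of $\Sp_4(F_v)$ cannot be a quotient of the Weil representations of both a split and an anisotropic quaternary space. Indeed, by the conservation relation its first occurrence indices in these two Witt towers have sum at least $12$ (\cite[\S1]{SZ} for $v$ finite, and \cite[\S7]{SZ} for $v$ real). Hence $B''$ is split at every finite place and ramified at every real place. This is impossible, because $d$ is odd.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:heegner}]
Let $i\neq j$. By Lemma \ref{lem:vanish}, all the $c_T(\varphi)$ vanish. Take $\mathbf v=(1,k)$, where $K=F(k)$. Then $H_{\mathbf v}$ is the diagonal copy of $K^\times/F^\times$, and $\mathcal D_{\mathbf v}=\{(z_K,z_K),(\bar z_K,\bar z_K)\}$. The orbit of $\mathbf v$ is closed in $\widehat V^2$. So $h\mapsto\varphi(h^{-1}\mathbf v)$ can be any locally constant function of compact support on $H_{\mathbf v}(\Fh)\backslash H(\Fh)$. Concentrating it near the identity, and letting $\vartheta$ vary, we find
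\[
\sum_{z\in\{z_K,\bar z_K\}}\int_{[K]}\ell\big(\phi([z,t])\big)\,\ell\big(\phi'([z,t])\big)\,dt=0
\]
for all $\phi\in\pi_i$ and $\phi'\in\pi_j$. Replace $\phi'$ by its translate by $t'\in\widehat K^\times$, and average the resulting identity over $t'\in[K]$. This gives
\[
\ell\big(P_K(\phi)\big)\,\ell\big(P_K(\phi')\big)+\ell\big(\overline{P_K(\phi)}\big)\,\ell\big(\overline{P_K(\phi')}\big)=0,
\]
where the bar is complex conjugation on the first factor of $A(\C)\otimes\C$.

Now take $\phi$ and $\phi'$ to be the $e_i$- and $e_j$-components of the element defining $x$. Since $x$ is defined over $F$, both terms are equal to $\ell(e_ix)\ell(e_jx)$, which is therefore zero. The terms with $i=j$ vanish by Lemma \ref{lem:diag}.
\end{proof}

\section{The Albanese kernel and nonvanishing of $L$-functions}\label{sec:proof}
We return to $J=\prod_{f\in\mathcal F}A_f$, with all levels $N_f$ squarefree, and fix $z\in T(J)$. Choose a finite set of primes $S$ containing those dividing the $N_f$. We also require it to contain enough other primes $p$ that the coefficients $a_p$ distinguish all the Galois conjugates of all the forms in $\mathcal F$. Apply Proposition \ref{prop:move}. For $u\in\Omega$ let $F$, $\chi$ and $x$ be as given there, and let $\pi_f$ be the twist by $\chi$ of the base change of $f$ to $F$.

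Call a CM extension $K/F$ \emph{suitable} if it splits at every finite place at which some $\pi_f$ is ramified. Let $\eta_K$ denote its quadratic character.

\begin{lemma}\label{lem:sign}
For each $f\in\mathcal F$, the representation $\pi_f$ has root number $-1$. If $K$ is suitable, then $\pi_f\otimes\eta_K$ has root number $+1$.
\end{lemma}
\begin{proof}
The real places contribute $(-1)^d=-1$. A finite place $w$ not above $N_f$ contributes $\chi_w(-1)$. The product of these is $1$, since $\chi$ is trivial at all the other places. If $p\mid N_f$, there are $d-1$ places above $p$. Each has residue degree one and trivial $\chi_w$, and so contributes $-a_p(f)=\pm1$. As $d-1$ is even, this proves the first claim.

Twisting by $\eta_K$ multiplies the local root number by $\eta_{K,w}(-1)$ at every finite place, and does not change it at infinity. The product of these factors is $(-1)^d=-1$.
\end{proof}

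\begin{proposition}\label{prop:crit}
Suppose that, for some $u\in\Omega$ and some suitable $K$, we have
\[
L'(\tfrac12,\pi_f)\,L(\tfrac12,\pi_f\otimes\eta_K)\neq0\qquad\text{for all }f\in\mathcal F.
\]
Then $z$ is torsion.
\end{proposition}
\begin{proof}
Every prime in $S$ has a place of $F$ of degree one above it at which $\chi$ is trivial. So the representations $\pi_{f^\sigma}$, for $f\in\mathcal F$ and $\sigma:E_f\to\C$, are pairwise non-isomorphic. By the Jacquet--Langlands correspondence and Faltings' isogeny theorem, the $A_f^\chi$ are pairwise non-isogenous simple quotients of the Jacobians of the curves $X$ of section \ref{sec:heegner}, with endomorphism algebras $E_f$. Each has a place of toric reduction, so none acquires complex multiplication.

We apply the Gross--Zagier formula \cite[Theorem 1.2]{YZZ13}. It shows that the map
\[
P_K:\Pi_{A_f^\chi}\to A_f^\chi(K)\otimes\Q
\]
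is nonzero provided that $L(s,\pi_f)L(s,\pi_f\otimes\eta_K)$ has a simple zero at $s=\frac12$, and that each finite component $\pi_{f,w}$ has a nonzero $K_w^\times$-invariant linear form. The first condition is our hypothesis, together with Lemma \ref{lem:sign}. The second holds because, at every finite place $w$, either $K_w$ is split or $\pi_{f,w}$ is an unramified principal series.

By Nekov\'a\v r's form of Kolyvagin's theorem \cite[Theorem 3.2]{Ne}, the nonvanishing of a Heegner point implies that $A_f^\chi(K)\otimes\Q$ has dimension one over $E_f$. As $P_K$ is $E_f$-linear, it is surjective. Taking the product over $f$, we see that $x=P_K(\phi)$ in $J^\chi(K)\otimes\Q$ for some $\phi\in\Pi_{J^\chi}$. Proposition \ref{prop:heegner} gives $\ell(x)^2=0$. By part (3) of Proposition \ref{prop:move}, $z$ is zero in $R$, and hence torsion.
\end{proof}

The results stated in the introduction now follow.

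\begin{proof}[Proof of Theorem \ref{thm:criterion}]
We have $L(f\otimes\rho_u,s)=L(s-\frac12,\pi_f)$, so (1) follows from Lemma \ref{lem:sign}. Friedberg and Hoffstein \cite[Theorem B]{FH} show that, if prescribed local components of a quadratic character at finitely many places are compatible with root number $+1$, then some quadratic twist with those components has nonzero central value. By Lemma \ref{lem:sign}, there is therefore a suitable $K$ with $L(\frac12,\pi_f\otimes\eta_K)\neq0$. Part (2) follows from Proposition \ref{prop:crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Forms of squarefree level do not have complex multiplication. Since $\Omega$ has positive density and $r(f)=1$, Conjecture \ref{conj:min} provides $u\in\Omega$ for which every $L(s,\pi_f)$ vanishes to order at most two at the centre. By Lemma \ref{lem:sign} the order is odd, so it is one.

Fix this $u$, and let $F(\sqrt a)$ be the field cut out by $\chi$. Consider the covers
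\[
\Spec F[t^{\pm1},\sqrt{at}]\to\Spec F[t^{\pm1}]\to\Spec\Q[t^{\pm1}].
\]
The induced representation is the twist of $\rho_u$ by the character of $\sqrt t$, so this is a twisting family. All its generic ranks are zero, because the top curve is rational over $F$. The set of negative $t\in\Q$ which are squares at every prime below a ramified place of some $\pi_f$ has positive density. For such $t$, the field $K=F(\sqrt t)$ is suitable. By Conjecture \ref{conj:min}, we may choose $t$ so that every $L(s,\pi_f\otimes\eta_K)$ vanishes to order at most one at the centre. By Lemma \ref{lem:sign} the order is even, so it is zero. Now apply Proposition \ref{prop:crit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curves}]
All cusp forms of weight two and prime level are new, so Theorem \ref{thm:main} applies to $J_0(p)$ and its quotients. For a curve $X$ with a rational point and Jacobian $J$, we have $h(X)=\mathbf 1\oplus h_1(J)\oplus\LL$. Effective motives divisible by $\LL$ carry no zero-cycles. Hence
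\[
T(\Sym^nX)\otimes\Q=\bigoplus_{2\leq s\leq n}\CH_0(\Sym^sh_1(J)),
\]
which is a direct summand of $T(J)\otimes\Q$. This proves (1).

Similarly, $T(X_0(M)\times X_0(N))\otimes\Q$ is a direct sum of groups $\CH_0(h_1(A_f)\otimes h_1(A_{f'}))$, where the levels of $f$ and $f'$ divide $M$ and $N$ respectively. The varieties $A_f$ and $A_{f'}$ are not isogenous, and each such group is a direct summand of $T(A_f\times A_{f'})\otimes\Q$. This proves (2).
\end{proof}

\section{Other remarks}
\subsection{The rest of $T(X\times X)$}
Let $X=X_0(p)$ have genus $g$, and let $M_1,\dots,M_g$ be the Hecke eigenspaces in $h_1(X)$, with complex coefficients. Then $T(X\times X)\otimes\C$ is the direct sum of the $g^2$ groups $\CH_0(M_i\otimes M_j)$. Under Conjecture \ref{conj:min}, those with $i\neq j$ vanish by Theorem \ref{thm:main}. What remains of the others corresponds to the symmetric squares of the Galois representations attached to the newforms. These do not occur in $\wedge^2V$, and the method does not reach them. The analogous families have generic rank two, and Heegner points then give no information. We also say nothing about the finiteness of $T(J)$, which is expected in addition to its being torsion.

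\subsection{Certifying that a cycle is torsion}
Proposition \ref{prop:crit} is unconditional, and its hypothesis is the nonvanishing of finitely many real numbers. When it holds, it can in principle be verified by computing them to finite precision. It therefore gives a way of proving that a given cycle is torsion without finding the rational equivalence. Conjecture \ref{conj:min} is needed only to guarantee that such a certificate exists. As in \cite{Do}, the conjecture governs whether the procedure terminates, and not whether its output is correct.

\end{document}
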